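\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\ba}{\mathbf a}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Planar quasiminimisers]
{Planar quasiminimisers, unique continuation and bounds for the gradient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\frenchspacing

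\begin{abstract}
We prove that quasiminimisers of the $p$-energy in the plane have the strong
unique continuation property, with a doubling inequality and a three circles
theorem of optimal form. No differential equation is used. As an application,
minimisers of non-differentiable functionals with H\"older continuous
coefficients have isolated critical points.
\end{abstract}

\maketitle

\section{Introduction}

\noindent In this paper we study unique continuation for functions that minimise
the $p$-energy only up to a constant factor. Fix $1<p<\infty$, $Q\geq1$ and a
domain $\Omega\subset\C$. A real function $u\in W^{1,p}_{\loc}(\Omega)$ is a
\emph{$Q$-quasiminimiser} if
\begin{equation}\label{qmin}
\int_{\{\phi\neq0\}}|\nabla u|^p\leq Q\int_{\{\phi\neq0\}}|\nabla(u+\phi)|^p
\end{equation}
for every compactly supported $\phi\in W^{1,p}(\Omega)$. Integrating over the
support of $\phi$ instead gives the same class \cite{Bj}.

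The notion is due to Giaquinta and Giusti \cite{GG84}. It covers the local
minimisers of all functionals $\int F(z,u,\nabla u)$ with
$|\xi|^p\leq F(z,s,\xi)\leq Q|\xi|^p$, whether or not $F$ is convex or
differentiable. Quasiminimisers are locally H\"older continuous \cite{GG84}, and
we always take the continuous representative. They also satisfy Harnack's
inequality \cite{DT}. Unique continuation, on the other hand, fails from
dimension three on, already for solutions of elliptic equations \cite{Mi,Mar}.

In the plane the known positive results concern equations. For linear ones with
measurable coefficients they go back to Bers and Nirenberg, see
\cite[Chapter~16]{AIM}. The $p$-Laplace equation was treated in
\cite{Al,BI,Man}, and Lipschitz coefficients in \cite{AS,GK}. More recently
Mercuri \cite{Me1,Me2} allowed terms of order zero, and Zhang \cite{Zh} found an
Almgren-type formula for $p$-harmonic functions. For quasiminimisers the question
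has, to our knowledge, remained open, even for $p=2$ and for functions vanishing
on an open set. Our first result settles it.

\begin{thm}\label{main}
Let $u$ be a non-constant quasiminimiser in a domain $\Omega\subset\C$. Then for
every $z_0\in\Omega$ there are $c>0$ and $n<\infty$ such that
\[
\osc_{\D(z_0,r)}u\geq c\,r^n\qquad\text{for all small }r>0.
\]
Further, $\nabla u\neq0$ almost everywhere. In particular, a quasiminimiser that
vanishes to infinite order at a point, or on a set of positive measure, vanishes
identically.
\end{thm}

The usual planar proofs extract a quasiregular map from the equation, either by
differentiating it or by pairing the solution with its stream function. Neither
is possible here. For instance, $u(x+iy)=x^3$ is a quasiminimiser whose gradient
vanishes on a line and which has no stream function, see Remark~\ref{example}.

Our argument has a parallel in the work of Astala, Clop, Faraco, J\"a\"askel\"ainen and
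Koski \cite{ACFJK} on nonlinear Beltrami equations. They bound the Jacobian of a
homeomorphic solution from below by proving a regularity estimate for its
inverse. A real function has no inverse in the plane, but it has one along each
ray, namely the distance at which $|u|$ first reaches a given level. Finite order
of vanishing is a H\"older estimate for this inverse. We show that if successive
levels are reached too quickly on many rays, then a superlevel set must have many
components. The number of components is in turn controlled by their area.

\medskip

The argument is quantitative. We write $M(z,r)=\sup_{\D(z,r)}|u|$.

\begin{thm}\label{doubling}
Let $u\not\equiv0$ be a $Q$-quasiminimiser in $\Omega$ and let
$\D(z_0,10R)\Subset\Omega$. Then
\[
\beta:=1+\log_2\frac{M(z_0,10R)}{M(z_0,R)}<\infty,
\]
and the following hold with constants $C,c>0$ depending only on $p$ and $Q$.
\begin{enumerate}
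\item At most $C\beta$ components of $\{u\neq0\}\cap\D(z_0,10R)$ meet
$\D(z_0,R)$.
\item If $\D(z,4r)\subset\D(z_0,R)$, then $M(z,2r)\leq2^{C\beta}M(z,r)$.
\item For $0<r\leq R$,
\[
M(z_0,R)\leq2\,M(z_0,r)^{\theta}M(z_0,10R)^{1-\theta},\qquad
\theta=\frac{c}{\log(2R/r)}.
\]
\end{enumerate}
\end{thm}

The harmonic polynomials $\Re z^n$ show that the linear dependence on $\beta$ and
the order of $\theta$ cannot be improved. The proof uses only the maximum
principle and a growth lemma for components of superlevel sets, so it applies to
any continuous function with these two properties.

For harmonic functions the relation between growth and sign changes is classical
and rests on complex analysis; see Nazarov, Polterovich and Sodin \cite{NPS} and
their references to Gelfond and Nadirashvili. Closest in spirit to our approach
are two works that combine the maximum principle with planar topology. Granlund
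and Marola \cite{GM} obtain vanishing properties for quasilinear equations when
the boundary data have finitely many extrema, and Bou-Rabee, Cooperman and
Ganguly \cite{BCG} count sign components of harmonic functions on planar graphs.
Growth lemmas in narrow domains go back to Landis \cite{La}. The search for a
small disk with a smaller doubling index is familiar from \cite{NPS,LM}.

\medskip

Lastly, consider the functional
\begin{equation}\label{functional}
\int\ba(z,u)\,|\nabla u|^p,
\end{equation}
where, for some $L\geq1$ and $0<\alpha<1$,
\begin{equation}\label{acondition}
L^{-1}\leq\ba\leq L,\qquad
|\ba(z,s)-\ba(z',s')|\leq L\,(|z-z'|+|s-s'|)^\alpha.
\end{equation}
In general it has no Euler--Lagrange equation, but its local minimisers are
$C^{1,\gamma}_{\loc}$-regular \cite{GG83,Man2}. Once Theorem~\ref{doubling} is
available, we can follow ideas of \cite{ACFJK}: freezing the
coefficients, quasiregularity of the derivatives in the autonomous case, and the
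Hurwitz theorem.

\begin{thm}\label{critical}
Assuming \eqref{acondition}, let $u$ be a non-constant local minimiser of
\eqref{functional} in $\Omega$. Then the critical points of $u$ are isolated.
More precisely, for every $z_0\in\Omega$ there are $c>0$ and $0<n<\infty$ such
that $|\nabla u(z)|\geq c\,|z-z_0|^n$ near $z_0$.
\end{thm}

When $\ba=\ba(z)$, isolation of critical points is classical for $p=2$, and was
proved in \cite{AS} for all $p$ if $\ba$ is Lipschitz.

Theorem~\ref{doubling} is proved in Section~\ref{doublingsec}. We deduce
Theorems~\ref{main} and~\ref{critical} from it in Section~\ref{gradientsec}.

\section{Doubling estimates}\label{doublingsec}

\subsection{Quasiminimisers and the growth property}

Let $0<\kappa\leq\frac14$. We denote by $\cG_\kappa(\Omega)$ the class of
continuous $u:\Omega\to\R$ such that each of the functions $v=\pm(u-\lambda)$,
$\lambda\in\R$, has the following two properties.
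\begin{itemize}
\item[(G1)] No component of $\{v>0\}$ is relatively compact in $\Omega$.
\item[(G2)] Suppose $\D(z,R)\Subset\Omega$, $v(z)>0$, and $v\leq0$ at some point
of $\overline{\D(z,\kappa R)}$. Then $\sup_Gv\geq8v(z)$, where $G$ is the
component of $\{v>0\}\cap\D(z,R)$ containing $z$.
\end{itemize}
By (G1), in any disk $B\Subset\Omega$ a point where $v>0$ can be joined to
$\partial B$ by a path in $\{v>0\}\cap\overline B$. In particular, $u$ obeys the
maximum and minimum principles. The class is preserved by affine maps of the
target and by similarities of the plane.

The next result is a planar form of De Giorgi's oscillation lemma. We include the
proof because we need it for a single component.

\begin{prop}\label{growth}
Every $Q$-quasiminimiser in $\Omega$ belongs to $\cG_\kappa(\Omega)$ for some
$\kappa=\kappa(p,Q)$.
\end{prop}

\begin{proof}
Each $v=\pm(u-\lambda)$ is a $Q$-quasiminimiser. If a component $G$ of $\{v>0\}$
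were relatively compact, then \eqref{qmin} with $\phi=-v\chi_G$ would give
$\nabla v=0$ in $G$. This is impossible, since $v=0$ on $\partial G$. Thus (G1)
holds.

Let $z$, $R$ and $G$ be as in (G2), with $\kappa$ to be chosen, and put
$w=v\chi_G$. Since $v=0$ on $\partial G\cap\D(z,R)$, the function $w$ is
continuous in $\D(z,R)$ and belongs to $W^{1,p}(\D(z,R))$. Let $\psi=(w-k)_+$
with $k\geq0$, let $s<t\leq R$, and let $\eta$ be a standard cut-off function
between $\D(z,s)$ and $\D(z,t)$. Testing \eqref{qmin} for $v$ with
$\phi=-\eta\psi$ gives
\[
\int_{\D(z,s)}|\nabla\psi|^p\leq C\int_{\D(z,t)\setminus\D(z,s)}|\nabla\psi|^p
+\frac{C}{(t-s)^p}\int_{\D(z,t)}\psi^p.
\]
Filling the hole and iterating, as in \cite[Lemma~6.1]{Giu}, we obtain the
Caccioppoli estimate
\begin{equation}\label{cacc}
\int_{\D(z,2r)}|\nabla\psi|^p\leq\frac{C(p,Q)}{r^p}\int_{\D(z,4r)}\psi^p,
\qquad 4r\leq R.
\end{equation}

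Now let $\kappa R\leq r\leq R/4$, $\mu=\sup_{\D(z,4r)}w$ and
$k_j=(1-2^{-j})\mu$. Suppose that $\sup_{\D(z,r)}w>k_m$. By (G1), every circle
$\partial\D(z,\rho)$, $r<\rho<2r$, contains a point where $w>k_m$ and a point
where $w=0$. For $0\leq j<m$ put $E_j=\{k_j<w<k_{j+1}\}\cap\D(z,2r)$. Integrating
over these circles, and then using H\"older's inequality and \eqref{cacc} with
$k=k_j$, we get
\begin{equation}\label{layers}
r\,2^{-j-1}\mu\leq\int_{E_j}|\nabla w|\leq
C\,r^{\frac2p-1}\,2^{-j}\mu\,|E_j|^{1-\frac1p}.
\end{equation}
Hence $|E_j|\geq c\,r^2$. The sets $E_j$ are disjoint, so $m$ is bounded in terms
of $p$ and $Q$. It follows that $\sup_{\D(z,r)}w\leq\vartheta\sup_{\D(z,4r)}w$
with $\vartheta=\vartheta(p,Q)<1$. Choose $l$ with $\vartheta^l\leq\frac18$ and
take $\kappa=4^{-l}$.
\end{proof}

\begin{rem}
The proposition, and with it Theorem~\ref{doubling}, also holds for continuous
quasiminimisers of $\int|\nabla u|^p\omega$, where $\omega$ is a Muckenhoupt
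$A_p$ weight. The weighted H\"older inequality in \eqref{layers} then shows that
each $E_j$ carries a fixed proportion of $\int_{\D(z,4r)}\omega^{-1/(p-1)}$.
\end{rem}

In the rest of this section $u\in\cG_\kappa(\Omega)$, and $C,c$ denote positive
constants depending only on $\kappa$. We first show that a function must grow
quickly along a narrow component.

\begin{lem}\label{chain}
Let $v=\pm(u-\lambda)$, $\D(z_0,R)\Subset\Omega$ and $v(z_0)>0$. Let $G$ be the
component of $\{v>0\}\cap\D(z_0,R)$ containing $z_0$, and let $S=\sup_Gv$. Then
$G$ contains disjoint disks $D_1,\dots,D_n$, with radii $d_k$, such that
\[
\sum_{k=1}^nd_k\geq\frac{\kappa R}{12},\qquad v\leq2^{k-n}S\ \text{ in }D_k,
\qquad n\leq\log_2\frac{2S}{v(z_0)}.
\]
In particular,
\begin{equation}\label{area}
|G|\geq\frac{c\,R^2}{\log_2(2S/v(z_0))}.
\end{equation}
\end{lem}

\begin{proof}
If $G$ contains a disk of radius $\kappa R/4$, we take $n=1$. Otherwise
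$d(z):=\dist(z,\{v\leq0\})<\kappa R/4$ for all $z\in G\cap\D(z_0,R/2)$.

We construct points $z_k\in G$, starting from $z_0$. As long as
$z_k\in\D(z_0,R/2)$, put $B_k=\D(z_k,d(z_k)/\kappa)\subset\D(z_0,3R/4)$. Let
$G_k\subset G$ be the component of $\{v>0\}\cap B_k$ containing $z_k$, let
$\mu_k=\sup_{G_k}v$, and choose $z_{k+1}\in G_k$ with $v(z_{k+1})\geq\mu_k/2$. By
(G2) we have $\mu_{k+1}\geq4\mu_k$, while $v(z_0)\leq\mu_k\leq S$. Thus the
construction stops, at a point outside $\D(z_0,R/2)$.

The union of the disks $B_k$ is therefore connected and has diameter at least
$R/2$. By Vitali's lemma it is covered by the triples of a disjoint subfamily,
for which $\sum6\,d(z_k)/\kappa\geq R/2$. The corresponding disks
$\D(z_k,d(z_k))\subset G_k$, relabelled in their natural order, have the stated
properties. Finally, \eqref{area} follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Stars and planarity}

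Let $A>0$ and let $D\subset\Omega$ be a disk. An \emph{$A$-star in $D$ with $n$
branches} consists of a centre $a\in D$, disjoint open sectors $S_1,\dots,S_n$
with vertex $a$, points $z_k\in S_k\cap D$, and paths
$\gamma_k^+,\gamma_k^-\subset S_k\cap D$ starting at $z_k$, such that
\begin{itemize}
\item $|u|<A$ on the segment $[a,z_k]$;
\item $u>-A$ on $\gamma_k^+$, and $u>2A$ at its endpoint;
\item $u<A$ on $\gamma_k^-$, and $u<-2A$ at its endpoint.
\end{itemize}
We write $n(D,A)$ for the supremum of the number of branches of $A$-stars in $D$,
with $n(D,A)=0$ if there are none.

We will use the non-planarity of the graph $K_{3,3}$ in the form given by van
Kampen \cite{vK}, see also \cite{Tu}: \emph{if $x_1,x_2,x_3,z_1,z_2,z_3\in\C$ and
$E_{ik}$ is a path from $x_i$ to $z_k$ for all $i,k$, then
$E_{ik}\cap E_{jl}\neq\emptyset$ for some $i\neq j$ and $k\neq l$.} The paths
need not be simple.

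\begin{lem}\label{stars}
Let $D_1,\dots,D_m$ be disjoint disks contained in a disk $B\Subset\Omega$. Let
$N$ be the number of components of $\{u>A\}\cap B$ that meet
$\{u>2A\}\cap\bigcup_iD_i$. Then
\[
\sum_{i=1}^mn(D_i,A)\leq2(m+N).
\]
\end{lem}

\begin{proof}
Choose an $A$-star in each $D_i$ that has one. In each component $P$ of
$\{u>A\}\cap B$ containing endpoints of paths $\gamma^+$, join these endpoints by
a compact path connected set $T_P\subset P$. Then stop every $\gamma^+$ at its
first point in $\bigcup_PT_P$.

Consider the graph whose vertices are the centres and the sets $T_P$, and which
has one edge $[a,z_k]\cup\gamma_k^+$ for each branch. Multiple edges may occur.
As subsets of the plane, the vertices are disjoint, an edge meets only the two
vertices that it joins, and two edges can meet only at a common centre. On all of
these sets $u>-A$. There are at most $m+N$ vertices, so it is enough to show that
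there are at most twice as many edges as vertices.

Suppose not. Take a spanning forest. Each remaining edge closes a cycle that
contains an edge of the forest, and so two such cycles share an edge. Hence the
graph has two vertices $X_1,X_2$ joined by three paths $\pi_1,\pi_2,\pi_3$ with
no edge and no other vertex in common. Pick $x_1\in X_1$ and $x_2\in X_2$. Pick
an edge of $\pi_k$, and denote the point and the negative path of its branch by
$z_k$ and $\gamma_k^-$. Following $\pi_k$ from $z_k$ in its two directions, we
get planar paths $E_{1k}$ and $E_{2k}$ ending at $x_1$ and $x_2$.

Let $B'\Subset B$ be a disk containing all the segments and paths of the stars
and all the sets $T_P$, and fix $x_3\in\partial B'$. The path $E_{3k}$ first
follows $\gamma_k^-$. It then runs to $\partial B'$ inside $\{u<-A\}$, which is
possible by (G1), and finally along $\partial B'$ to $x_3$.

Let $k\neq l$. The paths $E_{1k}$ and $E_{2l}$ are disjoint, since they use
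different edges and different vertices. Moreover, $E_{3k}$ does not meet
$E_{1l}\cup E_{2l}$. Indeed, its first part lies in the sector and the disk of
its own branch, and so avoids all centres and all other edges. It also avoids the
sets $T_P$, because $u<A$ on it. On the second part $u<-A$, and the third part
lies outside $B'$. This contradicts van Kampen's theorem.
\end{proof}

\subsection{The inverse function along rays}

We now show that fast growth produces stars with many branches.

\begin{lem}\label{rays}
Let $D=\D(z_0,4r)\Subset\Omega$, and let $\cJ$ be the set of integers $j$ with
$M(z_0,r)\leq2^{-j}<M(z_0,2r)$. Then
\[
\sum_{j\in\cJ}\frac1{1+n(D,2^{-j})}\leq C.
\]
\end{lem}

\begin{proof}
We may assume that $z_0=0$ and $r=1$, and we write $\D_s=\D(0,s)$. It suffices to
bound the sum over a finite subset of $\cJ$. After discarding at most two
indices, we may also assume that $M(0,1)<2^{-j-1}$ for every $j$ in the sum.

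\medskip

\noindent{\em Step 1. Construction of a branch.}\quad Suppose that
$\D(z,\rho)\Subset\Omega$, $|u(z)|=A/2$, and $|u(\zeta)|=A$ for some $\zeta$ with
$|\zeta-z|\leq\kappa^2\rho$. We claim that $\D(z,\rho)$ contains paths
$\gamma^\pm$ from $z$ as in the definition of a star.

By symmetry, assume that $u(\zeta)=A$. Apply (G2) to $A-u$ in $\D(z,\kappa\rho)$.
As $A-u(z)\geq A/2$, we find a path $\gamma^-\subset\{u<A\}$ in this disk, from
$z$ to a point where $A-u>3A$. At that point $u+A<0$. Hence (G2) applies to $u+A$
in $\D(z,\rho)$, and it gives $\gamma^+$.

\medskip

\noindent{\em Step 2. Choice of the rays.}\quad Let $\Lambda$ be the largest of
the levels $2^{-j}$. By (G1) there is a path
$E\subset\{|u|>\Lambda\}\cap\overline{\D_3}$ from a point $w_1\in\D_2$ to a point
$w_2\in\partial\D_3$. Choose $a\in\overline{\D_{1/2}}$ at distance at least
$\frac12$ from the line through $w_1$ and $w_2$. The sine of the angle $w_1aw_2$
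is at least
\[
\frac{|w_1-w_2|}{2\,|w_1-a|\,|w_2-a|}>\frac1{20}.
\]
Thus there is an interval $I$ of length $\frac1{20}$ such that the ray
$\{a+se^{i\theta}:s>0\}$ meets $E$ for all $\theta\in I$.

For $\theta\in I$ let $s_j(\theta)$ be the first $s$ for which
$|u(a+se^{i\theta})|=2^{-j}$. These functions are lower semicontinuous, and
$\frac12\leq s_{j+1}<s_j\leq\frac72$. Therefore the gaps $g_j=s_j-s_{j+1}$
satisfy
\begin{equation}\label{gaps}
\sum_jg_j(\theta)\leq3,\qquad\theta\in I.
\end{equation}

\medskip

\noindent{\em Step 3. Most gaps are long.}\quad Fix $j$ with
$n=n(D,2^{-j})<\infty$, and put
\[
\delta=\frac1{160(n+1)},\qquad
X=\{\theta\in I:g_j(\theta)\leq\kappa^2\delta/4\}.
\]
For $\theta\in X$, Step~1 applies at $z=a+s_{j+1}(\theta)e^{i\theta}$ with
$A=2^{-j}$ and $\rho=\delta/4$. On $[a,z]$ we have $|u|\leq A/2$. As
$z\in\overline{\D_3}$ and $|z-a|\geq\frac12$, the disk $\D(z,\rho)$ lies in $D$
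and in the open sector with vertex $a$, direction $\theta$ and half-angle
$\delta$.

Consequently, points of $X$ at mutual distances at least $2\delta$ give the
branches of an $A$-star in $D$, and there are at most $n$ such points. It follows
that $|X|\leq4n\delta\leq|I|/2$. Hence $\int_Ig_j\geq c/(n+1)$, and it remains to
integrate \eqref{gaps} over $I$.
\end{proof}

\subsection{Lower bounds by counting components}

In this subsection we normalise $u\in\cG_\kappa(\Omega)$ so that, for some
$\beta\geq1$,
\begin{equation}\label{normal}
\D_{10}\Subset\Omega,\qquad M(0,10)\leq1,\qquad M(0,1)\geq2^{-\beta}.
\end{equation}
For $j\geq1$ let $N_j$ be the number of components of $\{u>2^{-j}\}\cap\D_{10}$
that meet $\{u>2^{1-j}\}\cap\D_8$. By \eqref{area}, applied to $u-2^{-j}$ in a
disk of radius $1$, each of them has area at least $c/j$. Thus
\begin{equation}\label{Nj}
N_j\leq Cj.
\end{equation}
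Since $\sum1/j$ diverges, this and Lemmas~\ref{stars} and~\ref{rays} already show
that $u$ cannot vanish on a disk in $\D_2$. We need a sharper bound, which comes
from the fact that $N_j/j$ is small on average.

\begin{lem}\label{lower}
Assuming \eqref{normal}, we have
\[
M(z,r)\geq2^{-C\beta r^{-1/4}},\qquad z\in\D_2,\quad0<r\leq1.
\]
\end{lem}

\begin{proof}
Let $K\geq1$ be a constant to be chosen. For $j\geq1$ put $i=\lceil j/K\rceil$
and $W_j=\{2^{-j}<u\leq2^{1-i}\}\cap\D_{10}$. Let $P$ be one of the components
counted by $N_j$, and take $\zeta\in P\cap\D_8$ with $u(\zeta)>2^{1-j}$. The
component of $P\cap\D(\zeta,1)$ containing $\zeta$ has area at least $c/j$.
Either it lies in $W_j$, or it contains a point $\zeta'$ with
$u(\zeta')>2^{1-i}$. In the second case \eqref{area} in $\D(\zeta',1)$ gives
$|P|\geq c/i$. Therefore
\begin{equation}\label{window}
1+N_j\leq C\Big(1+\frac jK+j\,|W_j|\Big).
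\end{equation}
A point at which $u=2^{-t}$ belongs to $W_j$ only if $t<j\leq K(t+1)$. Hence
\begin{equation}\label{overlap}
\sum_{j\geq1}\frac{|W_j|}{j}\leq C\log(2K).
\end{equation}

Suppose that $M(z,r)\leq2^{-J}$ for an integer $J>\beta$. We have
$M(z,3)\geq2^{-\beta}$. Apply Lemma~\ref{rays} at $z$ with the radii
$\frac32,\frac34,\dots$, down to the first one below $r$. All the disks involved
lie in $\D_8$, so by Lemma~\ref{stars} with $m=1$ we get
\[
\sum_{\beta<j\leq J}\frac1{1+N_j}\leq C\log\frac6r.
\]
Put $H=\sum_{\beta<j\leq J}1/j$. The Cauchy--Schwarz inequality, \eqref{window}
and \eqref{overlap} give
\[
H^2\leq\sum_{\beta<j\leq J}\frac{1+N_j}{j^2}\sum_{\beta<j\leq J}\frac1{1+N_j}
\leq C_0\Big(\frac HK+\log(2K)\Big)\log\frac6r,
\]
where $C_0\geq1$ does not depend on $K$. Choose $K=8C_0$. Then either
$H\leq K\log(2K)$ or $H\leq\frac14\log\frac6r$. As
$H\geq\log\frac{J+1}{\beta+1}$, in both cases $J\leq C\beta r^{-1/4}$.
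\end{proof}

The next step excludes components that reach $\D_1$ but on which $u$ is very
small.

\begin{prop}\label{height}
Assuming \eqref{normal}, let $G$ be a component of $\{u>0\}\cap\D_2$ that meets
$\D_1$. Then $\sup_Gu\geq2^{-C\beta}$.
\end{prop}

\begin{proof}
Write $\sup_Gu=2^{-t}$. Let $F(\beta)$ be the supremum of $t$ over all $\Omega$,
$u$ and $G$ as in the statement, with $\kappa$ fixed.

\medskip

\noindent{\em Step 1. A first bound.}\quad Assume that $t\geq1$ and apply
Lemma~\ref{chain} in $\D(z_0,1)$, where $z_0\in G\cap\D_1$. On the disk $D_k$ we
have $0<u\leq2^{-(t+n-k)}$. Lemma~\ref{lower} then gives
$d_k\leq C\beta^4(t+n-k)^{-4}$. Summing over $k$, we find
$c\leq C\beta^4t^{-3}$. Hence $F(\beta)\leq C\beta^{4/3}$.

\medskip

\noindent{\em Step 2. Self-improvement.}\quad Let $m$ be a large integer and
$\rho=1/(128m)$. By (G1), $G$ contains points $w_i$ with $|w_i|=1+i/(2m)$,
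$i=1,\dots,m$. The disks $D_i=\D(w_i,32\rho)$ are disjoint and lie in $\D_2$. Put
\[
\cJ_i=\{j\in\mathbb Z:M(w_i,\rho)\leq2^{-j}<M(w_i,10\rho)\},\qquad
\ell_i=\#\cJ_i.
\]
By Lemma~\ref{lower} we have $M(w_i,\rho)\geq2^{-J}$ with $J=C\beta m^{1/4}$, so
that $\cJ_i\subset[1,J]$. Lemma~\ref{rays} with the radii
$\rho,2\rho,4\rho,8\rho$ and the Cauchy--Schwarz inequality give
\[
\ell_i^2\leq C\sum_{j\in\cJ_i}\bigl(1+n(D_i,2^{-j})\bigr).
\]
We sum over $i$. For each fixed $j$ we apply Lemma~\ref{stars} to those $D_i$ for
which $j\in\cJ_i$, and then use \eqref{Nj}. This yields
\[
\sum_{i=1}^m\ell_i^2\leq C\sum_{i=1}^m\ell_i+C\sum_{1\leq j\leq J}N_j
\leq\frac12\sum_{i=1}^m\ell_i^2+Cm+C\beta^2m^{1/2}.
\]
Thus $\ell_i\leq C+C\beta m^{-1/4}$ for some $i$. We can therefore fix
$m=m(\kappa)$ and $\beta_0=\beta_0(\kappa)\geq2$ so that, whenever
$\beta\geq\beta_0$, there is an $i$ with $\ell_i+1\leq\beta/2$. For this $i$ the
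function
\[
z\mapsto\frac{u(w_i+\rho z)}{M(w_i,10\rho)}
\]
satisfies \eqref{normal} with $\beta/2$ in place of $\beta$. The component of
$\{u>0\}\cap\D(w_i,2\rho)$ containing $w_i$ lies in $G$, and so
$2^{-t}\geq2^{-J}\,2^{-F(\beta/2)}$. We have shown that
\[
F(\beta)\leq C\beta+F(\beta/2),\qquad\beta\geq\beta_0.
\]
Iterating this, and using Step~1 for $\beta<\beta_0$, we obtain
$F(\beta)\leq C\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{doubling}]
By Proposition~\ref{growth} we have $u\in\cG_\kappa(\Omega)$. After rescaling,
Lemma~\ref{lower} shows that if $u$ vanishes near $z_0$, then it vanishes in
$\D(z_0,R)$ whenever $\D(z_0,10R)\Subset\Omega$. The interior of the zero set is
thus relatively closed in $\Omega$, and hence empty. So $\beta<\infty$. We may
assume that $z_0=0$, $R=1$ and $M(0,10)=1$. Then $M(0,1)=2^{1-\beta}$ and
\eqref{normal} holds.

Let $0\leq A\leq2^{-\beta-1}$. The function $v=(u-A)/2$ satisfies \eqref{normal}
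with $\beta+2$ in place of $\beta$. By Proposition~\ref{height}, every component
of $\{u>A\}\cap\D_{10}$ that meets $\D_1$ contains a point of $\D_2$ where
$v\geq2^{-C\beta}$. By \eqref{area} its area is at least $c/\beta$. Thus there
are at most $C\beta$ such components. Taking $A=0$, and arguing in the same way
with $-u$, we get (1).

Next let $\D(z,4r)\subset\D_1$. Lemma~\ref{stars} gives
$n(\D(z,4r),2^{-j})\leq C\beta$ for every $j\geq1$. Here we use the bound just
proved when $j\geq\beta+1$, and \eqref{Nj} when $j<\beta+1$. By Lemma~\ref{rays},
at most $C\beta$ of the levels $2^{-j}$ lie in $[M(z,r),M(z,2r))$. This is (2).

Finally, $M(0,\frac14)\geq2^{-C\beta}$ by Lemma~\ref{lower}. Iterating (2), we
get $M(0,r)\geq2^{-C\beta\log(2/r)}$ for $0<r\leq1$. With
$\theta=1/(C\log(2/r))$ this reads $M(0,r)^\theta\geq2^{-\beta}=M(0,1)/2$, which
is (3).
\end{proof}

\section{Non-vanishing of the gradient}\label{gradientsec}

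\noindent We now derive the two remaining theorems from the doubling inequality.
The passage to a reverse H\"older inequality in the first proof is that of
Garofalo and Lin \cite{GL}.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\D(z_0,10R)\Subset\Omega$. By Theorem~\ref{doubling} applied to $u-u(z_0)$,
the function $u$ is not constant in $\D(z_0,R)$. For $z\in\D(z_0,R)$, the number
$\beta$ associated with $u-u(z)$ is at most
\[
2+\log_2\Big(\osc_{\D(z_0,10R)}u\,\Big/\osc_{\D(z_0,R)}u\Big).
\]
Hence there is a constant $K$, independent of $z$ and $r$, such that
\begin{equation}\label{oscdoubling}
0<\osc_{\D(z,2r)}u\leq K\osc_{\D(z,r)}u,\qquad\D(z,4r)\subset\D(z_0,R).
\end{equation}
Iterating at $z=z_0$ gives the first claim.

By the maximum and minimum principles,
$\osc_{\D(z,r)}u\leq\int_{\partial\D(z,\rho)}|\nabla u|$ for almost every
$\rho\in(r,2r)$. Combine this with \eqref{oscdoubling} and with the Caccioppoli
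estimate \eqref{cacc}, which holds in the same way for
$\psi=u-\inf_{\D(z,4r)}u$. For $\D(z,8r)\subset\D(z_0,R)$ we obtain
\[
\Big(\fint_{\D(z,2r)}|\nabla u|^p\Big)^{1/p}\leq\frac Cr\osc_{\D(z,4r)}u
\leq\frac{CK^2}r\osc_{\D(z,r)}u\leq4\pi CK^2\fint_{\D(z,2r)}|\nabla u|,
\]
and none of these terms is zero. By H\"older's inequality, $\{\nabla u\neq0\}$
occupies a fixed proportion of each such disk $\D(z,2r)$. Thus $\{\nabla u=0\}$
has no point of density and is a null set. As $\nabla u=0$ almost everywhere on
$\{u=0\}$, the last claim follows too.
\end{proof}

For Theorem~\ref{critical} we need two known results. The first is the Schauder
estimate of Giaquinta and Giusti \cite{GG83} for $p=2$, and of Manfredi
\cite{Man2} for general $p$. It says that under \eqref{acondition} a local
minimiser $w$ of \eqref{functional} in $\D_4$, with $|w|\leq M$, satisfies
\begin{equation}\label{schauder}
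\|w\|_{C^{1,\gamma}(\overline{\D_2})}\leq C,
\end{equation}
where $\gamma>0$ and $C$ depend only on $p$, $L$, $\alpha$ and $M$.

The second is that the complex gradient $\partial_zU$ of a planar $p$-harmonic
function $U$ is quasiregular \cite{BI,Man}. By the Sto\"ilow factorisation,
unless $U$ is constant, the zeros of $\partial_zU$ are isolated and have positive
multiplicities, and they are counted by the argument principle.

\begin{proof}[Proof of Theorem~\ref{critical}]
Assume that $z_0=0$ and $u(0)=0$, and put $m(r)=\osc_{\D_r}u$. Since $u$ is an
$L^2$-quasiminimiser in the sense of \eqref{qmin}, that is, with $Q=L^2$,
estimate \eqref{oscdoubling} gives $m(2r)\leq Km(r)$ for small $r$.

\medskip

\noindent{\em Step 1. Freezing the coefficient.}\quad The function
$u_r(z)=u(rz)/m(r)$ is a local minimiser of \eqref{functional} with the
coefficient $\ba(rz,m(r)s)$. For small $r$ this coefficient satisfies
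\eqref{acondition}, and $|u_r|\leq K^2$ in $\D_4$. By \eqref{schauder}, every
sequence $r\to0$ has a subsequence along which $u_r\to U$ in
$C^1(\overline{\D_2})$.

The coefficients converge locally uniformly to the constant $\ba(0,0)$, so the
minimality passes to the limit for smooth variations. Thus $U$ is $p$-harmonic in
$\D_2$. It is not constant, since $\osc_{\D_1}U=1$. In particular, $\nabla U$ has
only finitely many zeros in $\overline{\D_1}$.

It follows that there is an $\eta>0$ such that, for every small $r$, we have
$|\nabla u_r|\geq\eta$ on some circle $|z|=s$ with $\frac12\leq s\leq1$. Indeed,
otherwise some limit $U$ would have a critical point on each of these circles.

\medskip

\noindent{\em Step 2. A Hurwitz argument.}\quad Let $r_k=4^{-k}$. For large $k$
choose $\rho_k\in[r_k/2,r_k]$ so that $|\nabla u|\geq\eta\,m(r_k)/r_k$ on
$|z|=\rho_k$. Let $\iota_k$ be the winding number of $\partial_zu$ along this
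circle.

Any sequence of indices has a subsequence along which
\[
u_{r_k}\to U,\qquad\rho_k/r_k\to s\in[\tfrac12,1],\qquad
\rho_{k+1}/r_k\to s'\in[\tfrac18,\tfrac14].
\]
We have $|\nabla U|\geq\eta$ on $|z|=s$, and $|\nabla U|\geq4\eta/K^2$ on
$|z|=s'$. Hence, for large $k$ in the subsequence, $\iota_k$ and $\iota_{k+1}$
are the numbers of zeros of $\partial_zU$ in $\D_s$ and $\D_{s'}$, counted with
multiplicity. It follows that $\iota_k\geq\iota_{k+1}\geq0$ for all large $k$,
and so $\iota_k$ is eventually constant.

Consequently no limit $U$ as above has a critical point in $s'\leq|z|\leq s$. By
compactness there is a $c>0$ such that
\[
|\nabla u(z)|\geq c\,\frac{m(r_k)}{r_k},\qquad\rho_{k+1}\leq|z|\leq\rho_k,
\]
for all large $k$. These annuli cover a punctured neighbourhood of the origin,
and $m(r)$ is bounded below by a power of $r$ by Theorem~\ref{main}.
\end{proof}

\begin{rem}\label{example}
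Theorem~\ref{critical} does not extend to all quasiminimisers. Let
$u(x+iy)=x^3$; one-dimensional examples of this kind go back to \cite{GG84}. On
every horizontal interval $I$ we have $\sup_Iu_x\leq C\fint_Iu_x$. By Jensen's
inequality, $\int_I|u_x|^p\leq C^p\int_I|u_x+\phi_x|^p$ whenever $\phi$ vanishes
at the endpoints of $I$. Fubini's theorem now gives \eqref{qmin}.

This function has no stream function near the imaginary axis. That is, there is
no divergence free field $\sigma$ with $\sigma\cdot\nabla u\geq|\nabla u|^p$ and
$|\sigma|\leq C|\nabla u|^{p-1}$. For, given a non-zero test function
$\chi(y)\geq0$, the flux $\Phi(x)=\int\chi\,\sigma_1\,dy$ would be comparable to
$|x|^{2p-2}$. On the other hand, $\Phi'=\int\chi'\sigma_2\,dy=O(|x|^{2p-2})$,
which forces $\Phi=O(|x|^{2p-1})$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Al} G. Alessandrini, \emph{Critical points of solutions to the
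$p$-Laplace equation in dimension two}, Boll. Un. Mat. Ital. A (7) \textbf{1}
(1987), 239--246.

\bibitem{AS} G. Alessandrini and M. Sigalotti, \emph{Geometric properties of
solutions to the anisotropic $p$-Laplace equation in dimension two}, Ann. Acad.
Sci. Fenn. Math. \textbf{26} (2001), 249--266.

\bibitem{ACFJK} K. Astala, A. Clop, D. Faraco, J. J\"a\"askel\"ainen and
A. Koski, \emph{Nonlinear Beltrami operators, Schauder estimates and bounds for
the Jacobian}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{34} (2017),
1543--1559.

\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic partial
differential equations and quasiconformal mappings in the plane}, Princeton
University Press, 2009.

\bibitem{Bj} A. Bj\"orn, \emph{A weak Kellogg property for quasiminimizers},
Comment. Math. Helv. \textbf{81} (2006), 809--825.

\bibitem{BI} B. Bojarski and T. Iwaniec, \emph{$p$-harmonic equation and
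quasiregular mappings}, Partial differential equations (Warsaw, 1984), Banach
Center Publ. \textbf{19} (1987), 25--38.

\bibitem{BCG} A. Bou-Rabee, W. Cooperman and S. Ganguly, \emph{Unique
continuation on planar graphs}, preprint, 2023.

\bibitem{DT} E. DiBenedetto and N. S. Trudinger, \emph{Harnack inequalities for
quasi-minima of variational integrals}, Ann. Inst. H. Poincar\'e Anal. Non
Lin\'eaire \textbf{1} (1984), 295--308.

\bibitem{GL} N. Garofalo and F.-H. Lin, \emph{Monotonicity properties of
variational integrals, $A_p$ weights and unique continuation}, Indiana Univ.
Math. J. \textbf{35} (1986), 245--268.

\bibitem{GG83} M. Giaquinta and E. Giusti, \emph{Differentiability of minima of
non-differentiable functionals}, Invent. Math. \textbf{72} (1983), 285--298.

\bibitem{GG84} M. Giaquinta and E. Giusti, \emph{Quasi-minima}, Ann. Inst.
H. Poincar\'e Anal. Non Lin\'eaire \textbf{1} (1984), 79--107.

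\bibitem{Giu} E. Giusti, \emph{Direct methods in the calculus of variations},
World Scientific, 2003.

\bibitem{GM} S. Granlund and N. Marola, \emph{Some remarks on sign changing
solutions of a quasilinear elliptic equation in two variables}, arXiv:1206.1474.

\bibitem{GK} C.-Y. Guo and M. Kar, \emph{Quantitative uniqueness estimates for
$p$-Laplace type equations in the plane}, Nonlinear Anal. \textbf{143} (2016),
19--44.

\bibitem{vK} E. R. van Kampen, \emph{Komplexe in euklidischen R\"aumen}, Abh.
Math. Sem. Univ. Hamburg \textbf{9} (1933), 72--78.

\bibitem{La} E. M. Landis, \emph{Some problems of the qualitative theory of
second order elliptic equations (case of several independent variables)},
Russian Math. Surveys \textbf{18} (1963), 1--62.

\bibitem{LM} A. Logunov and E. Malinnikova, \emph{Nodal sets of Laplace
eigenfunctions: estimates of the Hausdorff measure in dimensions two and three},
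Oper. Theory Adv. Appl. \textbf{261} (2018), 333--344.

\bibitem{Man} J. J. Manfredi, \emph{$p$-harmonic functions in the plane}, Proc.
Amer. Math. Soc. \textbf{103} (1988), 473--479.

\bibitem{Man2} J. J. Manfredi, \emph{Regularity for minima of functionals with
$p$-growth}, J. Differential Equations \textbf{76} (1988), 203--212.

\bibitem{Mar} O. Martio, \emph{Counterexamples for unique continuation},
Manuscripta Math. \textbf{60} (1988), 21--47.

\bibitem{Me1} C. Mercuri, \emph{Unique continuation, nonexistence and bubbling
for the critical $p$-Laplace equation in the plane}, arXiv:2609.34204.

\bibitem{Me2} C. Mercuri, \emph{Unique continuation, nonexistence and bubbling
for the critical $p$-Laplace equation II: the degenerate elliptic case and higher
dimensions}, arXiv:2611.06694.

\bibitem{Mi} K. Miller, \emph{Nonunique continuation for uniformly parabolic and
elliptic equations in self-adjoint divergence form with H\"older continuous
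coefficients}, Arch. Rational Mech. Anal. \textbf{54} (1974), 105--117.

\bibitem{NPS} F. Nazarov, L. Polterovich and M. Sodin, \emph{Sign and area in
nodal geometry of Laplace eigenfunctions}, Amer. J. Math. \textbf{127} (2005),
879--910.

\bibitem{Tu} W. T. Tutte, \emph{Toward a theory of crossing numbers},
J. Combinatorial Theory \textbf{8} (1970), 45--53.

\bibitem{Zh} Y. R.-Y. Zhang, \emph{An Almgren-type formula for planar
$p$-harmonic functions}, arXiv:2608.30847.

\end{thebibliography}

\end{document}
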